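\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Np}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title{The Willmore functional in codimension two and the singularly perturbed Ginzburg-Landau energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the codimension two analogue of the modified De Giorgi conjecture in every dimension $n\geq3$. For $u:\Omega\subset\R^n\to\C$, we add to the Ginzburg-Landau energy the squared $L^2$ norm of $\Delta u+\eps^{-2}(1-|u|^2)u$ and divide by $|\log\eps|$. This functional $\Gamma$-converges to $\pi\int_\Sigma(1+|H|^2)$ at every closed oriented $C^2$ submanifold $\Sigma$ of dimension $n-2$. Along any sequence on which it is bounded, the energy splits into a diffuse part and a rectifiable varifold with square integrable mean curvature. The proof rests on a clearing-out theorem in a window of scales just above $\eps$, and on a locality theorem for the mean curvature of varifolds that need not be integral.
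\end{abstract}

\tableofcontents

\section{Introduction}

A real valued phase field describes an interface through the Allen-Cahn energy
\[
\int_\Omega\Big(\frac\eps2|\nabla u|^2+\frac{W(u)}{\eps}\Big)dx,\qquad W(u)=\frac{(1-u^2)^2}{4},
\]
whose $\Gamma$-limit is a multiple of the perimeter \cite{MM}. The gradient of the area is the mean curvature, so De Giorgi \cite{DG} proposed to approximate the Willmore functional by squaring the gradient of this energy. In the form given to it by Bellettini and Paolini \cite{BP}, the proposal concerns
\begin{equation}\label{scalar}
\int_\Omega\Big(\frac\eps2|\nabla u|^2+\frac{W(u)}{\eps}\Big)dx+\frac1\eps\int_\Omega\Big(\eps\Delta u-\frac{W'(u)}{\eps}\Big)^2dx .
\end{equation}
The upper bound is in \cite{BP}. The lower bound is due to R\"oger and Sch\"atzle, and in the plane also to Nagase and Tonegawa \cite{NT}.

\begin{theorem}[\cite{BP,RS}]\label{thRS}
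Let $n\in\{2,3\}$ and $\Omega\subset\R^n$. At every set $D\Subset\Omega$ with $C^2$ boundary, the functionals \eqref{scalar} $\Gamma$-converge in $L^1$ to $c\int_{\partial D}(1+H^2)$, where $c=\int_{-1}^1\sqrt{2W}$.
\end{theorem}

The main step in \cite{RS} is that the energy concentrates on an integral varifold; see \cite{NW} for higher dimensions under a stronger integrability assumption. De Giorgi's original functional is treated in \cite{BFP}, and non-smooth interfaces are discussed in \cite{BMO}. Rizzi \cite{Ri} studied volume constrained critical points of the second term of \eqref{scalar} whose nodal sets approach the Clifford torus.

A real valued function only describes hypersurfaces. For curves in $\R^3$, for surfaces in $\R^4$, and in general in codimension two, the classical order parameter is a map $u:\Omega\to\C$. Let $\Omega\subset\R^n$ be open, $n\ge3$, and set
\[
m=n-2,\qquad L=|\log\eps|,
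\]
\[
e_\eps(u)=\frac12|\nabla u|^2+\frac{(1-|u|^2)^2}{4\eps^2},\qquad f_\eps(u)=-\Delta u-\frac{(1-|u|^2)u}{\eps^2}.
\]
For smooth $u$, the counterparts of the two terms of \eqref{scalar} are
\[
\E_\eps(u)=\frac1L\int_\Omega e_\eps(u)\,dx,\qquad \W_\eps(u)=\frac1L\int_\Omega|f_\eps(u)|^2dx .
\]
The zero set of $u$ is detected by the Jacobian $Ju=du^1\wedge du^2$, which we regard as an $m$-current. Given an $m$-current $M$, we write $u_\eps\to M$ if $Ju_\eps\to\pi M$ in the dual of $C_c^{0,1}(\Omega')$ for every $\Omega'\Subset\Omega$.

The relation between $\E_\eps$ and the area is well understood. Jerrard and Soner \cite{JS} and Alberti, Baldo and Orlandi \cite{ABO} identified its $\Gamma$-limit as $\pi$ times the mass. Critical points concentrate on stationary varifolds, by Lin and Rivi\`ere \cite{LR} and Bethuel, Brezis and Orlandi \cite{BBO}. The heat flow converges to motion by mean curvature, by Ambrosio and Soner \cite{AS} and Bethuel, Orlandi and Smets \cite{BOS}.

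Here we ask whether $\W_\eps$ approximates the Willmore functional. The corresponding lower bound is also the slope inequality in the scheme of Sandier and Serfaty \cite{SS} for limits of gradient flows. The closest earlier work we know is by Moser \cite{Mo}. It treats $n=3$, with results pointing to $\Gamma$-convergence to the elastica functional of generalized curves, and our statements overlap with his in that dimension. We answer the question in all dimensions.

An integer rectifiable current $M$, with mass measure $\|M\|$, is called \emph{$C^2$-rectifiable} if countably many $m$-dimensional $C^2$ submanifolds cover $\|M\|$-almost every point. Their mean curvature vectors agree almost everywhere on the overlaps, and so define a vector field $H_M$. Mean curvature always means the trace of the second fundamental form.

\begin{theorem}\label{main}
Let $n\ge3$ and let $M$ be an integer rectifiable $(n-2)$-cycle in $\Omega$.
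\begin{itemize}
\item[(i)] If $M$ is $C^2$-rectifiable, $u_\eps\to M$ and $\sup_\eps\E_\eps(u_\eps)<\infty$, then
\[
\liminf_{\eps\to0}\E_\eps(u_\eps)\ge\pi\|M\|(\Omega),\qquad
\liminf_{\eps\to0}\W_\eps(u_\eps)\ge\pi\int|H_M|^2d\|M\| .
\]
\item[(ii)] If $M$ is a compact oriented $C^2$ submanifold without boundary, with locally constant integer multiplicity, then there are maps $u_\eps\to M$ for which both limits exist and both inequalities are equalities.
\end{itemize}
In particular, at every $M$ as in (ii),
\begin{equation}\label{gamma}
\Gamma\text{-}\lim_{\eps\to0}\,(\E_\eps+\W_\eps)(M)=\pi\int(1+|H_M|^2)\,d\|M\| .
\end{equation}
\end{theorem}

For curves and surfaces, self-intersections are allowed.

\begin{corollary}\label{corimm}
Let $n\in\{3,4\}$, and let $M$ be the current of a smooth immersion of a closed oriented $(n-2)$-manifold into $\Omega$. If there is no cancellation, that is if $\|M\|(\Omega)$ is the volume of the immersion, then \eqref{gamma} holds.
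\end{corollary}

The lower bound comes from the following compactness theorem, which assumes nothing on the limit. We write $j(u)=u^1\nabla u^2-u^2\nabla u^1$.

\begin{theorem}\label{structure}
There is $\eta=\eta(n)>0$ with the following property. Let $\eps\to0$ along a sequence and let $\sup_\eps(\E_\eps+\W_\eps)(u_\eps)<\infty$. Pass to a subsequence such that $u_\eps\to M$ and
\[
L^{-1}e_\eps(u_\eps)\,dx\rightharpoonup\mu,\qquad L^{-1}|f_\eps(u_\eps)|^2dx\rightharpoonup\nu,\qquad L^{-1/2}j(u_\eps)\rightharpoonup\xi .
\]
Then $\xi\in H^1_{loc}$ is curl free, and there is a rectifiable $(n-2)$-varifold $V$ in $\Omega$, with density at least $\eta$ and mean curvature $H_V\in L^2(\|V\|)$, such that
\begin{equation}\label{split}
\mu=\tfrac12|\xi|^2dx+\|V\|,\qquad \nu\ge(\dv\xi)^2dx+|H_V|^2\|V\|,\qquad \pi\|M\|\le\|V\| .
\end{equation}
Moreover $H_V$ is normal to $V$, and $H_V=H_\Sigma$ holds $\|V\|$-almost everywhere on every $(n-2)$-dimensional $C^2$ submanifold $\Sigma$.
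\end{theorem}

This extends the decomposition of the energy found in \cite{BBO,BOS} from solutions to arbitrary maps with $\W_\eps$ bounded. Three difficulties have to be met.

First, an $L^2$ bound on the mean curvature of an $m$-dimensional surface is critical for the monotonicity formula when $n=4$ and supercritical when $n\ge5$. The arguments of \cite{BBO,BOS} use monotonicity at every point, and here it fails at some points.

Second, the energy of a vortex is spread over all the scales between $\eps$ and $1$. Thus a few vortices at which monotonicity fails could send energy far away.

Third, $\pi^{-1}V$ need not be integral. Pigati and Stern \cite{PS} found non-integer densities even when $f_\eps(u_\eps)=0$. Hence the locality theorems of Sch\"atzle \cite{Sc}, Leonardi and Masnou \cite{LM} and Menne \cite{Me}, which are stated for integral varifolds, cannot be used to identify $H_V$.

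\begin{remark}\rm
(a) The diffuse terms in \eqref{split} do occur. For real $\phi\in C_c^\infty(\Omega)$, the maps $(1-\eps^2L|\nabla\phi|^2)^{1/2}e^{i\sqrt L\phi}$ give $V=0$, $\xi=\nabla\phi$ and $\nu=(\Delta\phi)^2dx$.

(b) The lower bounds are local, so by mollification they also hold for $u_\eps\in H^2_{loc}$.

(c) We do not compute the $\Gamma$-limit at general singular currents, and we do not prove that every limit $M$ is $C^2$-rectifiable. For such currents our lower bound is \eqref{split}.
\end{remark}

\section{Some useful facts in geometry and measure theory}

We use the following result of \cite{JS,ABO}. If $\E_\eps(u_\eps)$ is bounded, then along a subsequence $u_\eps\to M$ for an integer rectifiable $m$-cycle $M$, and every weak limit $\mu$ of $L^{-1}e_\eps(u_\eps)dx$ along this subsequence satisfies
\begin{equation}\label{JS}
\pi\|M\|\le\mu .
\end{equation}

Let $V$ be a rectifiable $m$-varifold with real density $\theta>0$ and weight $\|V\|$. We denote by $S(x)$ the orthogonal projection onto its approximate tangent plane, and we set $\nabla^S=S\nabla$ and $\dv_SX=\tr(S\nabla X)$. The mean curvature is defined by
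\begin{equation}\label{firstvar}
\int\dv_SX\,d\|V\|=-\int H_V\cdot X\,d\|V\|,\qquad X\in C^1_c .
\end{equation}
If $\theta\ge\eta$, the Sobolev inequality of Allard \cite{Al} and Michael and Simon (see \cite[\S18]{Si}), followed by H\"older's inequality, gives
\begin{equation}\label{sobolev}
\int\varphi\,d\|V\|\le C(n,\eta)\,\|V\|(\{\varphi>0\})^{1/m}\int\big(|\nabla^S\varphi|+|H_V|\varphi\big)d\|V\|
\end{equation}
for $0\le\varphi\in C^1_c$. For $m=1$, one bounds $\theta(x)\varphi(x)$ directly by using $X(y)=\varphi(y)(y-x)/\max\{|y-x|,r\}$ in \eqref{firstvar} and letting $r\to0$.

The next lemma is due to Ambrosio and Soner \cite{AS}. We recall its proof.

\begin{lemma}\label{AS}
Let $\lambda$ be a Radon measure, and let $A$ be a bounded Borel field of symmetric matrices with $A\le I$ and $\tr A=m$. Suppose that $\dv(A\lambda)=H\lambda$ with $H\in L^1_{loc}(\lambda)$, and that $\liminf_{r\to0}r^{-m}\lambda(B_r(x))\ge\eta>0$ for $\lambda$-almost every $x$. Then $\lambda=\|V\|$ for a rectifiable $m$-varifold with $S=A$, $H_V=H$ and $\theta\ge c(m)\eta$.
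\end{lemma}

\begin{proof}
Let $x$ be a Lebesgue point of $A$ and $H$ at which the density bound holds. Radial test fields, together with $A\le I$ and $\tr A=m$, show that $e^{Cr}r^{-m}\lambda(B_r(x))$ is nondecreasing for small $r$. So this ratio has a finite limit $\ell\ge\eta$. Any weak limit $\tau$ of $r^{-m}\lambda(x+r\,\cdot)$ satisfies $\tau(B_s)=\ell s^m$ and $\dv(A(x)\tau)=0$. Hence $\tau$ is invariant under translations in the range of $A(x)$.

If this range has dimension $k$, then $B_2$ contains $cs^{-k}$ disjoint such translates of $B_s$, and therefore $k\le m$. A symmetric matrix with rank at most $m$, trace $m$ and eigenvalues at most $1$ is an orthogonal projection of rank $m$. We conclude by Allard's rectifiability theorem \cite[Theorem 42.4]{Si}.
\end{proof}

Finally we introduce Fermi coordinates adapted to a circle valued map.

\begin{lemma}\label{fermi}
Let $\Sigma\subset\R^n$ be a smooth closed oriented $m$-dimensional submanifold. There are a positive orthonormal normal frame $(\nu_1,\nu_2)$ and a smooth map $\gamma:\R^n\setminus\Sigma\to S^1$, equal to $1$ outside a ball, such that $\gamma=z/|z|$ near $\Sigma$ in the coordinates $x=y+z_1\nu_1(y)+z_2\nu_2(y)$, $y\in\Sigma$. In these coordinates $dx=(1+O(|z|))\,d\mathcal H^m(y)\,dz$ and
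\begin{equation}\label{fermiexp}
\nabla z_a\cdot\nabla z_b=\delta_{ab}+O(|z|^2),\qquad \Delta z_a=-H_\Sigma(y)\cdot\nu_a(y)+O(|z|).
\end{equation}
\end{lemma}

\begin{proof}
Pull the normal bundle back to a tubular neighbourhood of $\Sigma$. Glue it to the trivial line bundle on $S^n\setminus\Sigma$ by means of the normalized tautological section. The resulting Hermitian line bundle is trivial, because $H^2(S^n;\mathbb Z)=0$. Since the tube retracts onto $\Sigma$, a unitary trivialization can be chosen constant along the normal discs near $\Sigma$. It can also be chosen to agree with the tautological section near infinity. This trivialization gives the frame, and it turns the section into $\gamma$.

At every point of the tube $\nabla z_a\cdot\nu_b(y)=\delta_{ab}$, and the component of $\nabla z_a$ along $T_y\Sigma$ vanishes for $z=0$. This gives the first expansion. The function $z_a$ vanishes on $\Sigma$ and is linear on normal lines. So on $\Sigma$ we have $0=\Delta_\Sigma z_a=\Delta z_a+H_\Sigma\cdot\nu_a$, which gives the second.
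\end{proof}

\section{Functional setting}

\subsection{Pointwise identities}

For $\alpha,\beta\in\C$ we write $\alpha\cdot\beta=\mathrm{Re}(\bar\alpha\beta)$ and $\alpha\times\beta=\mathrm{Im}(\bar\alpha\beta)$. Given a smooth map $u$, we set
\[
\rho=1-|u|^2,\qquad p=\frac{\rho^2}{4\eps^2},\qquad j=u\times\nabla u,\qquad T_{ik}=e_\eps(u)\delta_{ik}-\partial_iu\cdot\partial_ku .
\]
Since $|u|^2\alpha\cdot\beta=(u\times\alpha)(u\times\beta)+(u\cdot\alpha)(u\cdot\beta)$, we have, with $f=f_\eps(u)$,
\begin{align}
\partial_iu\cdot\partial_ku&=j_ij_k+\tfrac14\partial_i\rho\,\partial_k\rho+\rho\,\partial_iu\cdot\partial_ku,\label{id1}\\
f\cdot\partial_ku&=(u\times f)j_k-\tfrac12(u\cdot f)\partial_k\rho+\rho\,f\cdot\partial_ku .\label{id2}
\end{align}
Direct computation also gives
\begin{equation}\label{id3}
\dv j=-u\times f,\qquad \dv T=f\cdot\nabla u,\qquad \tr T=m\,e_\eps(u)+2p,
\end{equation}
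\begin{equation}\label{id4}
-\Delta\rho+2\eps^{-2}|u|^2\rho=2|\nabla u|^2-2u\cdot f .
\end{equation}

\subsection{Scale invariant quantities}

In the rest of this section $v$ is a smooth map on $B_4=B_4(0)$ with
\begin{equation}\label{lip}
|v|+\eps|\nabla v|\le C_0,\qquad C_0=C_0(n),
\end{equation}
and constants depend only on $n$. The symbols $\rho,p,j$ refer to $v$, and $e=e_\eps(v)$, $g=f_\eps(v)$. We will often use the consequence
\begin{equation}\label{rhograd}
|\rho||\nabla v|\le2C_0\sqrt p .
\end{equation}
Multiplying \eqref{id4} by $\zeta^2\rho$, where $\zeta\in C^1_c(B_4)$, we get
\begin{equation}\label{modulus}
\int\zeta^2\big(|\nabla\rho|^2+\eps^{-2}|v|^2\rho^2\big)\le C\int\zeta^2|\rho|\big(|\nabla v|^2+|g|\big)+C\int|\nabla\zeta|^2\rho^2 .
\end{equation}
For $B_r(x)\subset B_4$ we define
\[
E(x,r)=r^{-m}\int_{B_r(x)}e,\qquad P(x,r)=r^{-m}\int_{B_r(x)}p,\qquad F(x,r)=r^{2-m}\int_{B_r(x)}|g|^2,
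\]
and $I(x;s,r)=\int_s^r\sqrt{F(x,t)}\,dt/t$.

\begin{lemma}\label{lemmono}
We have
\begin{equation}\label{mono}
r\,\partial_rE\ge2P-\sqrt{2EF}.
\end{equation}
Consequently, for $\eps\le s\le r$,
\begin{align}
\sqrt{E(x,s)}&\le\sqrt{E(x,r)}+I(x;s,r),\label{mono2}\\
\int_{B_r(x)}\frac{p(y)}{|y-x|^m}\,dy&\le C\big(1+E(x,r)+I(x;\eps,r)^2\big).\label{mono3}
\end{align}
\end{lemma}

\begin{proof}
Integrating $\dv(T(y)(y-x))$ over $B_r(x)$ and using \eqref{id3}, we find
\[
r\int_{\partial B_r(x)}\big(e-|\partial_rv|^2\big)=\int_{B_r(x)}\big(me+2p+g\cdot\partial_{y-x}v\big).
\]
The Cauchy-Schwarz inequality gives \eqref{mono}. Dropping $P$ and integrating the resulting inequality for $\sqrt E$ gives \eqref{mono2}.

The left-hand side of \eqref{mono3} equals $P(x,r)+m\int_0^rP(x,t)\,dt/t$. The range $t<\eps$ contributes at most $C$, by \eqref{lip}. For the rest, \eqref{mono} gives
\[
2\int_\eps^rP\,\frac{dt}t\le E(x,r)+I(x;\eps,r)\sup_{\eps\le t\le r}\sqrt{2E(x,t)},
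\]
and we apply \eqref{mono2}.
\end{proof}

\subsection{A decomposition of $j$}

Fix a smooth function $\chi$ on $[0,\infty)$ with $\chi(s)=1/s$ for $s\ge1/2$. Set
\[
\omega=\chi(|v|^2)j,\qquad q=j-\omega,\qquad b_{ik}=\partial_i\omega_k-\partial_k\omega_i .
\]
Where $|v|^2>1/2$, the field $\omega$ is locally the gradient of the phase of $v$. So \eqref{lip} and \eqref{rhograd} give
\begin{equation}\label{bq}
|b|\le Cp\,\one_{\{\rho\ge1/2\}},\qquad |q|^2\le Cp .
\end{equation}
We denote by $\Np$ the Newtonian potential, so that $\Delta\Np\phi=\phi$. Its kernel is a multiple of $|x|^{-m}$.

\begin{lemma}\label{hodge}
In any ball $B\subset B_4$ of radius $r$ we can write $j=j^1+j^2+j^3+h$, where $h$ is harmonic in $B$, $j^1_k=\sum_i\partial_i\Np(\one_Bb_{ik})$ and
\[
\int_B|j^1|^2\le C\iint_{B\times B}\frac{p(y)p(y')}{|y-y'|^m},\qquad \int_B|j^2|^2\le C\int_Bp,
\]
\[
\int_B\big(|j^3|^2+r^2|\nabla j^3|^2\big)\le Cr^2\int_B|g|^2 .
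\]
\end{lemma}

\begin{proof}
We have $\Delta j_k=\sum_i\partial_ib_{ik}+\sum_i\partial_i(\partial_iq_k-\partial_kq_i)+\partial_k\dv j$. So it is enough to set
\[
j^2_k=\sum_i\partial_i\big(\partial_i\Np(\one_Bq_k)-\partial_k\Np(\one_Bq_i)\big),\qquad j^3=\nabla\Np(\one_B\dv j).
\]
The estimates follow from \eqref{bq}, from $|\dv j|\le C_0|g|$, from the identity $\int|\nabla\Np\phi|^2=-\int\phi\,\Np\phi$ and from the $L^2$ boundedness of $\nabla^2\Np$.
\end{proof}

\section{Idea of the proof: a window of scales}

Theorem \ref{structure} is local. Rescaling a small ball multiplies $\eps$ by a constant and changes $L$ by a bounded amount, and it leaves densities unchanged. So we may assume that $\overline{B_5}\subset\Omega$ and $(\E_\eps+\W_\eps)(u_\eps)\le\Lambda$, and prove the theorem in $B_1$.

\subsection{The vorticity set}

An $L^2$ bound on $f_\eps(u_\eps)$ gives no pointwise bound on $u_\eps$ in high dimension. We first repair this, at the price of a constant factor in $\W_\eps$. The original maps will be used again at the very end, to recover the sharp constant.

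\begin{proposition}\label{propreg}
For small $\eps$ there are smooth maps $v=v_\eps$ satisfying \eqref{lip} in $B_4$ and
\begin{equation}\label{bound}
\int_{B_4}\big(e_\eps(v)+|f_\eps(v)|^2\big)\le9\Lambda L,\qquad \|v-u_\eps\|_{H^1(B_4)}\le C\eps\sqrt L .
\end{equation}
Moreover $e_\eps(v)-e_\eps(u_\eps)\to0$ as distributions in $B_4$.
\end{proposition}

From now on the notation of Section 3 refers to these maps. We set
\[
a=\frac1{4n},\qquad R=\eps^{1-a},\qquad R'=\eps^{1-a/2},\qquad Z_\sigma=\{x\in B_3:|\rho(x)|\ge\sigma\},
\]
where $0<\sigma<1$. The key observation is that the window $[\eps,R]$ is both short and long. It is so short that one bound on $\int_{B_R(x)}|g|^2$ makes $g$ negligible in \emph{every} ball of $B_R(x)$ of radius at least $\eps$, in any dimension. It is so long that it contains a fixed fraction of the $L$ scales on which a vortex carries energy. Inside the window we can therefore run the clearing-out argument of \cite{BBO}.

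\begin{proposition}\label{propclear}
There are $\eta_\sigma,\eps_\sigma>0$, depending only on $n$ and $\sigma$, such that if $\eps<\eps_\sigma$, $x\in Z_\sigma$ and
\begin{equation}\label{window}
\int_{B_R(x)}|g|^2\le\eps^{m-1},
\end{equation}
then $E(x,r)\ge\eta_\sigma L$ for all $r\in[R',R]$.
\end{proposition}

Above the window we use the maximal function
\[
\K(x)=\max_{R\le t\le1}\frac1{L\,t^{m-1/2}}\int_{B_t(x)}|g|^2,\qquad x\in B_3 .
\]
Let $K\ge1$ and $\K(x)\le K$. Then $F(x,t)\le KLt^{3/2}$ for $R\le t\le1$, so \eqref{mono2} and \eqref{bound} give
\begin{equation}\label{good}
\sqrt{E(x,s)}\le\sqrt{E(x,r)}+2\sqrt{KL}\,r^{3/4},\qquad E(x,s)\le CKL\qquad(R\le s\le r\le1).
\end{equation}
Since $a(m-1/2)\le1/4$, we also have $\int_{B_R(x)}|g|^2\le KL\eps^{m-3/4}$. Hence, for small $\eps$,
\begin{equation}\label{goodwindow}
\K(x)\le\eps^{-1/8}\quad\Longrightarrow\quad\eqref{window}.
\end{equation}
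The points where $\K$ is large carry little energy. More importantly, they carry little vorticity, even without dividing by $L$.

\begin{proposition}\label{propvort}
Let $\beta=1/(2m-1)$ and $A_K=\bigcup\{B_R(x):x\in B_3,\ \K(x)>K\}$. For small $\eps$ and every $K\ge1$,
\begin{equation}\label{va}
|A_K|+\frac1L\int_{A_K}e\le CK^{-\beta}.
\end{equation}
Moreover, for fixed $\sigma$ and $K$,
\begin{equation}\label{vb}
\limsup_{\eps\to0}\int_{Z_\sigma}p\le C_\sigma,\qquad \limsup_{\eps\to0}\int_{Z_\sigma\cap\{\K>K\}}p\le C_\sigma K^{-\beta/2},
\end{equation}
\begin{equation}\label{vc}
\int_{B_2}\big(p+|\nabla\rho|^2+|\rho||\nabla v|^2\big)=o(L).
\end{equation}
Here $C$ depends on $n$ and $\Lambda$, and $C_\sigma$ also on $\sigma$.
\end{proposition}

These three propositions are proved in Section 6.

\subsection{The limit varifold}

By \eqref{vc}, the energy is carried by $j$. In the decomposition of Lemma \ref{hodge}, only the field $j^1$ generated by the vortices can fail to converge strongly. Vortices with $\K\le K$ accumulate on a set where $\mu$ has density bounded below. The field generated by the other vortices is controlled by \eqref{vb} and a truncation of its potential. This will give a rectifiable varifold with a lower density bound, and that bound is all we need to identify the mean curvature.

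\begin{proposition}\label{proploc}
Let $V$ be a rectifiable $m$-varifold with density $\theta\ge\eta>0$ and $H_V\in L^2_{loc}(\|V\|)$. Let $\Sigma$ be an $m$-dimensional $C^2$ submanifold. At $\|V\|$-almost every point of $\Sigma$, the component of $H_V$ normal to $\Sigma$ equals $H_\Sigma$.
\end{proposition}

The proof follows the scheme of Sch\"atzle \cite{Sc}, in which height and tilt are estimated by each other. Inequality \eqref{sobolev} takes the place of integrality. This proposition and the lower bounds are proved in Section 7.

\section{The approximate solution}

\subsection{Construction}

We prove Theorem \ref{main}(ii), first for a smooth submanifold $\Sigma$ with multiplicity one. Let $U(z)=\varrho(|z|)z/|z|$ be the degree one solution of $\Delta U+(1-|U|^2)U=0$ in $\R^2$. It is smooth, with $1-\varrho(s)=O(s^{-2})$ and $\varrho'(s)=O(s^{-3})$ as $s\to\infty$ \cite{HH}. The equation then gives $\varrho''(s)=O(s^{-2})$. It follows that $(1-|U|^2)^2$ is integrable and
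\begin{equation}\label{vortex}
|\nabla^kU(z)|\le\frac{C}{(1+|z|)^k}\ \ (k=1,2),\qquad \int_{|z|<s}\partial_aU\cdot\partial_bU=\pi\delta_{ab}\log s+O(1).
\end{equation}
Let $\gamma$ be given by Lemma \ref{fermi}. Let $\zeta$ be a smooth cutoff function, supported in the tube where $\gamma=z/|z|$ and equal to $1$ for $|z|\le r_1$. We define
\[
u_\eps=\Big(1-\zeta\,\big(1-\varrho(|z|/\eps)\big)\Big)\gamma .
\]
Outside the tube $\{|z|<r_1\}$, the functions $e_\eps(u_\eps)$ and $f_\eps(u_\eps)$ are uniformly bounded and supported in a fixed ball. Inside it $u_\eps=U(z/\eps)$, so \eqref{fermiexp} and \eqref{vortex} give
\[
e_\eps(u_\eps)=\eps^{-2}e_1(U)(z/\eps)+O(1),\qquad f_\eps(u_\eps)=\frac1\eps\sum_{a=1}^2(H_\Sigma\cdot\nu_a)\,\partial_aU(z/\eps)+O(1).
\]
Integrating, we obtain $\E_\eps(u_\eps)\to\pi\mathcal H^m(\Sigma)$ and $\W_\eps(u_\eps)\to\pi\int_\Sigma|H_\Sigma|^2$. Moreover $j(u_\eps)\to j(\gamma)$ in $L^1$. Since $Ju$ is half the curl of $j(u)$, this gives $u_\eps\to\Sigma$.

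\subsection{Multiplicities and double points}

Our notion of convergence is metrizable. So, by a diagonal argument, the conclusion of (ii) passes to limits in the flat norm along which the mass and the Willmore integral converge. A closed $C^2$ submanifold is a $C^2$ limit of smooth ones. After choosing orientations, we may assume that the multiplicities are positive. A smooth component with multiplicity $d$ is the limit, as $\tau\to0$, of the $d$ disjoint copies $\{z=(k\tau,0)\}$, $1\le k\le d$. This proves Theorem \ref{main}(ii).

\begin{proof}[Proof of Corollary \ref{corimm}]
The current $M$ is $C^2$-rectifiable, and $\|M\|$ is the image of the volume measure of the immersion. So Theorem \ref{main}(i) gives the lower bound. For the upper bound we approximate $M$ by embedded submanifolds. If $n=3$, a generic small perturbation is embedded. If $n=4$, it has finitely many transversal double points, which we remove in three steps.

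First we make both sheets planar near the double point. Cutting off in a disc of radius $s$ costs $O(s^2)$. In orthogonal coordinates $(w_1,w_2)\in\R^2\times\R^2$, the sheets are now $\{w_2=0\}$ and $\{w_1=Aw_2\}$, with $A$ linear.

Next we replace $Aw_2$ by $\vartheta(\log|w_2|/\log s)Aw_2$, where $\vartheta=1$ on $(-\infty,1]$, $\vartheta=0$ on $[2,\infty)$, and $s$ is a new small parameter. The slope stays bounded, no intersection is created, and the cost is $O(1/|\log s|)$.

Near the double point the sheets are now the two coordinate planes. We identify each with $\C$ according to its orientation. We replace their union by the minimal surface $\{w_1w_2=\tau\}$, interpolating on fixed annuli. The cost tends to $0$ with $\tau$. In each step the currents and their masses converge.
\end{proof}

\section{Controlling the vorticity set}

\subsection{The proof of Proposition \ref{propreg}: running the heat flow}

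We solve $\partial_tv=-f_\eps(v)$ in $B_5\times(0,\eps^2]$, with $v=u_\eps$ on the parabolic boundary. The solution exists by the maximum principle, and its energy decreases. We take $v_\eps=v(\cdot,\eps^2)$.

The function $w=\partial_tv$ vanishes on $\partial B_5$, has initial value $-f_\eps(u_\eps)$, and solves
\[
\partial_tw=\Delta w+\eps^{-2}\big((1-|v|^2)w-2(v\cdot w)v\big).
\]
Thus $\frac12\frac d{dt}\|w\|_2^2+\|\nabla w\|_2^2\le\eps^{-2}\|w\|_2^2$, and
\[
\sup_{t\le\eps^2}\|w(t)\|_2^2\le9\|f_\eps(u_\eps)\|_2^2,\qquad \int_0^{\eps^2}\|\nabla w\|_2^2\,dt\le C\|f_\eps(u_\eps)\|_2^2 .
\]
Since $f_\eps(v)=-w$ and $v_\eps-u_\eps=\int_0^{\eps^2}w\,dt$, we obtain \eqref{bound}. For $\zeta\in C_c^1(B_4)$ we have
\[
\frac d{dt}\int\zeta e_\eps(v)=-\int\zeta|w|^2-\int w\cdot\partial_{\nabla\zeta}v=O(L).
\]
Hence $\int\zeta(e_\eps(v_\eps)-e_\eps(u_\eps))=O(\eps^2L)$.

It remains to prove \eqref{lip}. Fix a point of $B_4$, and rescale space by $\eps$ around it and time by $\eps^2$. Then $Y=|v|^2$ satisfies $\partial_tY-\Delta Y\le2Y(1-Y)$ in $B_1\times(0,1]$. For $C=C(n)$ large, the function $C(t^{-1}+(1-|x|^2)^{-2})$ is a supersolution, and it is infinite on the parabolic boundary. So $|v|\le C(n)$ in $B_{1/2}\times[1/2,1]$, and interior parabolic estimates bound the gradient at $(0,1)$. \qed

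\subsection{The proof of Proposition \ref{propclear}: clearing-out in the window}

In this proof constants depend only on $n$, and $o(1)$ denotes quantities that tend to $0$ at a rate depending only on $n$. Let $B_t(y)\subset B_R(x)$ with $t\ge\eps$. By \eqref{window} we have $F(y,t)\le t^{2-m}\eps^{m-1}$. This is at most $\eps$ if $m\ge2$, and at most $R$ if $m=1$. In all cases
\begin{equation}\label{smallF}
F(y,t)\le\eps^{1/2},\qquad I(y;\eps,t)\le L\eps^{1/4}=o(1).
\end{equation}

\medskip\noindent\textit{Step (i): decay of the energy.}
Let $2\eps\le r\le R$ and $0<\delta\le1/4$, and write $E,P,F$ for the values at $(x,r)$. We claim that
\begin{equation}\label{decay}
E(x,\delta r)\le C_1\delta^2E+C_1\delta^{-m}\big(\sqrt{PE}+P(1+E)+F\big).
\end{equation}
Let $B=B_{r/2}(x)$. We use \eqref{id1}, \eqref{rhograd} and \eqref{modulus}, together with $|\rho||g|\le p+\eps^2|g|^2$, $r^{-2}\rho^2\le p$ and $P\le E$. They give
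\[
r^{-m}\int_B\Big|e-\frac12|j|^2\Big|\le C\big(\sqrt{PE}+F\big).
\]
For $y\in B$ we split $B$ into the parts inside and outside $B_{r/2}(y)$. By \eqref{mono3} and \eqref{smallF},
\[
\int_B\frac{p(y')}{|y-y'|^m}\,dy'\le C\big(1+E(y,r/2)\big)+2^mP\le C(1+E).
\]
So Lemma \ref{hodge} gives a harmonic field $h$ with
\[
r^{-m}\int_B|j-h|^2\le C\big(P(1+E)+F\big).
\]
Since $\int_{B_{\delta r}(x)}|h|^2\le C\delta^n\int_B|h|^2$ and $|j|^2\le Ce$, the claim follows. We now fix $\delta$ so that $C_1\delta^2\le1/4$.

\medskip\noindent\textit{Step (ii): choice of a scale.}
Since $|\rho(x)|\ge\sigma$, the bound \eqref{lip} gives $E(x,\eps)\ge2c_\sigma$ for some $c_\sigma>0$. By \eqref{mono2} and \eqref{smallF},
\begin{equation}\label{lowE}
E(x,r)\ge c_\sigma\qquad\text{for }\eps\le r\le R .
\end{equation}
Suppose that $E(x,R')\le\eta L$ for some $\eta\le1$. Then $E(x,\cdot)\le CL$ on $[\eps,R']$. So the last term of \eqref{mono} has integral $o(1)$ on this interval, with respect to $dr/r$.

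The interval $[\eps,R']$ contains at least $cL$ consecutive intervals of the form $[\delta r,2r]$. The increments of $E(x,\cdot)$ over them add up to at most $\eta L$. Hence for one of them $E(x,2r)-E(x,\delta r)\le C\eta$. We integrate \eqref{mono} over $[\delta r,r]$ and over $[r,2r]$, using $P(x,t)\ge2^{-m}P(x,r)$ on the latter. This gives
\[
P(x,r)\le C\eta+o(1),\qquad E(x,r)\le E(x,\delta r)+C\eta+o(1).
\]
By \eqref{decay} and Young's inequality, $E(x,\delta r)\le(\frac12+CP)E+C(P+F)$. If $\eta$ and $\eps$ are small, we conclude that $E(x,r)\le\frac34E(x,r)+C\eta+o(1)$. For $\eta$ small in terms of $\sigma$, this contradicts \eqref{lowE}.

Thus $E(x,R')>\eta L$ for this $\eta$. By \eqref{mono2} and \eqref{smallF}, $E(x,r)\ge\eta L/2$ on $[R',R]$. \qed

\subsection{The proof of Proposition \ref{propvort}: two covering arguments}

\noindent\textit{Step (i): proof of \eqref{va}.}
We may assume that $K$ is large. If $\K(x)>K$, let $t_x$ be the largest $t\in[R,1]$ such that $\int_{B_t(x)}|g|^2\ge KLt^{m-1/2}$. By \eqref{bound} we have $t_x^{1/2}\le CK^{-\beta}$, so $5t_x<1$. For $t_x\le t\le1$ we have $F(x,t)\le KLt^{3/2}$, so \eqref{mono2} gives $E(x,5t_x)\le CKL$.

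By Vitali's lemma there are disjoint balls $B_{t_i}(x_i)$ of this family such that the balls $B_{5t_i}(x_i)$ cover $A_K$. Disjointness and \eqref{bound} give $\sum t_i^{m-1/2}\le C/K$. Hence
\[
|A_K|+\frac1L\int_{A_K}e\le CK\sum_it_i^m\le C\sup_it_i^{1/2}\le CK^{-\beta}.
\]

\medskip\noindent\textit{Step (ii): proof of \eqref{vb}.}
We adapt the covering argument used for the potential energy in \cite{BBO}. Let $1\le K\le\eps^{-1/8}$ and let $x\in Z_\sigma$ satisfy $\K(x)\le K$. By \eqref{goodwindow}, Proposition \ref{propclear} and \eqref{good},
\[
\eta_\sigma L\le E(x,r)\le CKL\qquad\text{for }R'\le r\le R .
\]
We divide \eqref{mono} by $E$, integrate over $[R',R]$ and use \eqref{smallF}:
\[
2\int_{R'}^R\frac{P(x,r)}{E(x,r)}\,\frac{dr}r\le\log\frac{CK}{\eta_\sigma}+o(1).
\]
Since $\log(R/R')=aL/2$, there is $r_x\in[R',R]$ such that
\[
\int_{B_{r_x}(x)}p\le\frac{C_\sigma(1+\log K)}{L}\int_{B_{r_x}(x)}e .
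\]
By the Besicovitch covering theorem, for every Borel set $D\subset Z_\sigma\cap\{\K\le K\}$,
\begin{equation}\label{besi}
\int_Dp\le\frac{C_\sigma(1+\log K)}{L}\int_{\bigcup_{x\in D}B_R(x)}e .
\end{equation}
We now split $Z_\sigma$ according to the size of $\K$. By \eqref{besi} and \eqref{bound}, the part where $\K\le1$ contributes at most $C_\sigma$ to $\int p$. For $k\ge1$ with $2^k\le\eps^{-1/8}$, the part where $2^{k-1}<\K\le2^k$ contributes at most $C_\sigma k\,2^{-k\beta}$, by \eqref{besi} and \eqref{va}. On the remaining part $\K>\frac12\eps^{-1/8}$. There we use $p\le e$ and \eqref{va}, and get a contribution at most $CL\eps^{\beta/8}=o(1)$. Summing over $k$ proves \eqref{vb}.

\medskip\noindent\textit{Step (iii): proof of \eqref{vc}.}
On $Z_\sigma$ we have $|\rho||\nabla v|^2\le C\eps^{-2}\le C_\sigma p$. Hence
\[
\int_{B_3}|\rho||\nabla v|^2\le C\sigma L+C_\sigma
\]
for small $\eps$. Since $\sigma$ is arbitrary, this integral is $o(L)$. Moreover $\int_{B_3}(|\rho||g|+\rho^2)\le C\eps L$. So \eqref{modulus} gives
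\[
\int_{B_2}\big(|\nabla\rho|^2+\eps^{-2}|v|^2\rho^2\big)=o(L).
\]
Outside $Z_{1/2}$ we have $p\le\eps^{-2}|v|^2\rho^2$, while $\int_{Z_{1/2}}p$ is bounded. \qed

\section{Passing to the limit}

\subsection{The proof of Proposition \ref{proploc}}

Write $\lambda=\|V\|$ and $H=H_V$. At $\lambda$-almost every point of $\Sigma$, the projection $S$ is the one onto $T\Sigma$. Fix such a point $x_0$, and write $B_r=B_r(x_0)$ in this proof. We may also assume that $x_0$ is a Lebesgue point of $S$, $H$ and $|H|^2$, that $r^{-m}\lambda(B_r)$ has a positive finite limit, and that $\lambda(B_r\setminus\Sigma)=o(r^m)$. Constants may depend on $x_0$. In particular
\[
\int_{B_r}(1+|H|^2)\,d\lambda\le Cr^m .
\]
Near $x_0$ we write $\Sigma=\{\Phi=0\}$, where $\Phi=(\Phi_1,\dots,\Phi_{n-m})$ is a $C^2$ submersion. We set
\[
D(r)=r^{-m-4}\int_{B_r}|\Phi|^2d\lambda .
\]

\medskip\noindent\textit{Step (i): the height controls the tilt.}
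Let $\zeta$ be a cutoff function between $B_{r/2}$ and $B_r$. With $X=\zeta^2\sum_a\Phi_a\nabla\Phi_a$ in \eqref{firstvar} and Young's inequality, we get
\[
\int\zeta^2|\nabla^S\Phi|^2d\lambda\le C\int_{B_r}\Big(r^{-2}|\Phi|^2+(1+|H|)|\Phi|\Big)d\lambda .
\]
Hence
\begin{equation}\label{tilt}
\int_{B_{r/2}}|\nabla^S\Phi|^2d\lambda\le Cr^{m+2}\big(D(r)+1\big).
\end{equation}

\medskip\noindent\textit{Step (ii): the tilt controls the height.}
We apply \eqref{sobolev} to $\varphi=\zeta^2|\Phi|^2$, where $\zeta$ is now a cutoff function between $B_{r/4}$ and $B_{r/2}$. Since $\varphi$ vanishes on $\Sigma$, we have $\lambda(\{\varphi>0\})^{1/m}=o(r)$. Moreover $|\Phi|\le Cr$ in $B_r$. Taking norms in $L^2(B_{r/2},\lambda)$, we find
\[
\int_{B_{r/4}}|\Phi|^2d\lambda\le o(r)\,\|\Phi\|\Big(r^{-1}\|\Phi\|+\|\nabla^S\Phi\|+r\|H\|\Big).
\]
By \eqref{tilt}, this gives $D(r/4)\le o(1)(D(r)+1)$. So $D$ is bounded as $r\to0$, and $\int_{B_r}|\nabla^S\Phi|^2d\lambda\le Cr^{m+2}$.

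\medskip\noindent\textit{Step (iii): conclusion.}
We take $X=\zeta\nabla\Phi_a$ in \eqref{firstvar}, with $\zeta$ as in Step (i). Since $\nabla^S\Phi=0$ almost everywhere on $\Sigma$,
\[
\Big|\int\zeta\big(\dv_S\nabla\Phi_a+H\cdot\nabla\Phi_a\big)d\lambda\Big|\le\frac Cr\,\lambda(B_r\setminus\Sigma)^{1/2}\Big(\int_{B_r}|\nabla^S\Phi|^2d\lambda\Big)^{1/2}=o(r^m).
\]
We divide by $\int\zeta\,d\lambda\ge cr^m$ and let $r\to0$. This gives $H\cdot\nabla\Phi_a=-\dv_{T\Sigma}\nabla\Phi_a$ at $x_0$. The right-hand side equals $H_\Sigma\cdot\nabla\Phi_a$, because $\Delta_\Sigma\Phi_a=0$. The vectors $\nabla\Phi_a(x_0)$ span the normal space, so the proof is complete. \qed

\subsection{The proof of Theorem \ref{structure}}

The fields $L^{-1/2}j(u_\eps)$ are bounded in $L^{4/3}_{loc}$, so the subsequence in the statement exists. We may also assume that the matrix valued measures $L^{-1}\partial_iu_\eps\cdot\partial_ku_\eps\,dx$ converge to some $\Pi$. We work in the setting of Section 4. By Proposition \ref{propreg}, the limits $\mu$, $\Pi$ and $\xi$ do not change in $B_4$ if $u_\eps$ is replaced by $v$. A hat denotes division by $\sqrt L$. Thus $\hat\jmath\rightharpoonup\xi$ in $L^2(B_4)$.

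\medskip\noindent\textit{Step (i): the defect measure.}
By \eqref{id1} and \eqref{vc}, in $B_2$ we have $\Pi=\lim\hat\jmath\otimes\hat\jmath\,dx$ and $\mu=\frac12\tr\Pi$. Hence
\begin{equation}\label{defect}
\mu=\tfrac12|\xi|^2dx+\lambda,\qquad \Pi=\xi\otimes\xi\,dx+Q\lambda,\qquad \lambda=\lim\tfrac12|\hat\jmath-\xi|^2dx,
\end{equation}
where $Q$ is a field of nonnegative symmetric matrices with $\tr Q=2$.

By \eqref{bq}, \eqref{vb} and \eqref{vc}, $b$ is bounded in $L^1(B_2)$ and $\hat q\to0$ in $L^2(B_2)$. So $\xi$ is curl free. Moreover $\dv\hat\jmath=-v\times\hat g$ is bounded in $L^2$. Hence $\xi\in H^1_{loc}(B_2)$.

We apply Lemma \ref{hodge} with $B=B_2$. Then $\hat\jmath^1\to0$ in $L^1(B_2)$, $\hat\jmath^2\to0$ in $L^2(B_2)$, and $\hat\jmath^3$ is bounded in $H^1(B_2)$. The harmonic fields $\hat h$ are therefore bounded in $L^1(B_2)$, hence precompact in $L^2(B_1)$. It follows that
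\begin{equation}\label{strong}
\hat\jmath-\hat\jmath^1\to\xi\qquad\text{strongly in }L^2(B_1).
\end{equation}

\medskip\noindent\textit{Step (ii): the lower density bound.}
For $K\in\mathbb N$, let $G_K$ be the closed set of all limits, along subsequences, of points $x_\eps\in Z_{1/2}$ with $\K(x_\eps)\le K$. Let $x\in G_K\cap B_1$. By \eqref{goodwindow} and Proposition \ref{propclear}, $E(x_\eps,R)\ge\eta_{1/2}L$. So \eqref{good} gives
\[
r^{-m}\mu\big(\overline{B_r(x)}\big)\ge\big(\sqrt{\eta_{1/2}}-2\sqrt K\,r^{3/4}\big)_+^2\qquad(0<r\le1).
\]
Setting $G=B_1\cap\bigcup_KG_K$, we conclude that
\begin{equation}\label{dens}
\liminf_{r\to0}r^{-m}\mu(B_r(x))\ge\eta_{1/2}\qquad\text{for every }x\in G .
\end{equation}

We claim that $\lambda(B_1\setminus G)=0$. Fix integers $K,K'\ge1$ and an open set $O\Subset B_1\setminus G_{K'}$. We split
\[
\one_{B_2}b=b'+b'',\qquad b''=\one_{B_2\cap\{\K>K'\}}\,b .
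\]
By \eqref{bq} and the definition of $G_{K'}$, for small $\eps$ the support of $b'$ is at a fixed positive distance from $O$. Since $b'$ is bounded in $L^1$, its contribution to $j^1$ is bounded on $O$.

Let $\psi$ be a component of $\Np b''$, and let $x\in B_1$ satisfy $\K(x)\le K$. By \eqref{goodwindow} and \eqref{smallF} we have $I(x;\eps,1)\le1+2\sqrt{KL}$. So \eqref{bq}, \eqref{mono3} and \eqref{bound} give
\[
|\psi(x)|\le C\int_{B_2}\frac{p(y)}{|y-x|^m}\,dy\le C_2KL .
\]
We test the Poisson equation for $\psi$ with the truncation of $\psi$ at the levels $\pm C_2KL$. This gives
\[
\int_{B_1\cap\{\K\le K\}}|\nabla\psi|^2\le\int_{\{|\psi|\le C_2KL\}}|\nabla\psi|^2\le C_2KL\,\|b''\|_{L^1}.
\]
By \eqref{bq} and \eqref{vb}, $\limsup\|b''\|_{L^1}\le C(K')^{-\beta/2}$. Together with \eqref{strong}, this yields
\[
\limsup_{\eps\to0}\int_{O\cap\{\K\le K\}}|\hat\jmath-\xi|^2\le CK(K')^{-\beta/2}.
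\]
The set $O\cap\{\K>K\}$ is contained in $A_K$. There we use $|\hat\jmath-\xi|^2\le Ce/L+2|\xi|^2$ and \eqref{va}. Exhausting $B_1\setminus G_{K'}$ by sets $O$, we obtain
\[
\lambda(B_1\setminus G)\le CK(K')^{-\beta/2}+CK^{-\beta}+\sup\Big\{\int_D|\xi|^2:\ D\subset B_1,\ |D|\le CK^{-\beta}\Big\}.
\]
The claim follows by letting first $K'\to\infty$ and then $K\to\infty$.

By \eqref{dens}, $\mathcal H^m(G)<\infty$, so $G$ is Lebesgue negligible. Hence, in $B_1$, the measure $\lambda$ is the restriction of $\mu$ to $G$. By differentiation of measures, $\lambda(B_r(x))/\mu(B_r(x))\to1$ at $\lambda$-almost every $x$. So \eqref{dens} holds for $\lambda$ at $\lambda$-almost every point of $B_1$.

\medskip\noindent\textit{Step (iii): the first variation.}
The tensors $T/L$, computed either for $v$ or for $u_\eps$, converge to
\[
T_0=\mu I-\Pi=\big(\tfrac12|\xi|^2I-\xi\otimes\xi\big)dx+(I-Q)\lambda .
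\]
For the maps $v$, the identities \eqref{id2} and \eqref{id3}, with \eqref{rhograd} and \eqref{vc}, give
\[
\dv(T/L)=-(\dv\hat\jmath)\,\xi-(\dv\hat\jmath)(\hat\jmath-\xi)+o(1)\qquad\text{in }L^1(B_1).
\]
The first term converges weakly to $-(\dv\xi)\xi$. By \eqref{defect}, the limit of the second, tested on $X\in C_c^1(B_1)$, is at most $C\|X\|_{L^2(\lambda)}$. Hence there is $H\in L^2(B_1,\lambda)$ such that
\begin{equation}\label{divT}
\dv T_0=-(\dv\xi)\,\xi\,dx+H\lambda .
\end{equation}
Since $\xi\in H^1_{loc}$ is curl free, $\dv(\frac12|\xi|^2I-\xi\otimes\xi)=-(\dv\xi)\xi$. So $\dv((I-Q)\lambda)=H\lambda$.

We can now apply Lemma \ref{AS} with $A=I-Q$. It shows that $\lambda=\|V\|$ in $B_1$, where $V$ is rectifiable with density at least $\eta(n)$. It also shows that $H=H_V$, and that $Q$ is the orthogonal projection onto the normal plane of $V$.

\medskip\noindent\textit{Step (iv): the sharp constant.}
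We return to $u_\eps$ and write $f=f_\eps(u_\eps)$. For every constant vector $X$ we have $|f|^2\ge2f\cdot\partial_Xu_\eps-|\partial_Xu_\eps|^2$. Dividing by $L$ and using \eqref{id3}, we get in the limit
\[
\nu\ge2X\cdot\dv T_0-\Pi X\cdot X .
\]
We take densities with respect to $\lambda$, which is singular with respect to $dx$. By \eqref{defect} and \eqref{divT}, at $\lambda$-almost every point
\[
\frac{d\nu}{d\lambda}\ge2X\cdot H-|QX|^2\qquad\text{for all }X\in\mathbb Q^n,\text{ hence for all }X\in\R^n .
\]
The left-hand side is finite almost everywhere. So $H$ is normal, and the choice $X=H$ gives $\nu\ge|H|^2\lambda$.

Similarly, \eqref{id3} gives $|f|^2/L\ge2c\,\dv j(u_\eps)/\sqrt L-c^2|u_\eps|^2$ for every $c\in\R$. Since $|u_\eps|^2\to1$ in $L^2$, we get $\nu\ge(2c\dv\xi-c^2)dx$, and hence $\nu\ge(\dv\xi)^2dx$. The two lower bounds for $\nu$ are mutually singular, so they can be added.

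The measure $\|V\|=\mu-\frac12|\xi|^2dx$ does not depend on the ball in which we have worked, so $V$ is defined in all of $\Omega$. We have $H_V\in L^2(\|V\|)$ because $\nu(\Omega)<\infty$. Since $\|M\|$ is singular with respect to $dx$, \eqref{JS} gives $\pi\|M\|\le\|V\|$. Finally $H_V$ is normal, so the last statement of the theorem follows from Proposition \ref{proploc}. \qed

\subsection{The proof of Theorem \ref{main}}

Part (ii) was proved in Section 5, and the first inequality in (i) follows from \eqref{JS}. For the second, we may pass to a subsequence along which $\W_\eps(u_\eps)$ converges to its lower limit, and assume that this limit is finite. Theorem \ref{structure} applies. Since $\pi\|M\|\le\|V\|$ and $M$ is $C^2$-rectifiable, we have $H_V=H_M$ at $\|M\|$-almost every point. Therefore
\[
\liminf_{\eps\to0}\W_\eps(u_\eps)\ge\nu(\Omega)\ge\int|H_V|^2d\|V\|\ge\pi\int|H_M|^2d\|M\| .
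\]
Together, (i) and (ii) give \eqref{gamma}. \qed

\end{document}
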